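\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Water waves with bounded spectrum]{Two dimensional water waves with bounded spectrum: almost global and global solutions}
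\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity waves in deep water, for smooth data whose Fourier transform has pointwise size $\e$. With no localization assumption, we prove that the solutions exist up to time $\e^{-N}$ for every $N$. If the Fourier transform is also H\"older continuous, with any positive exponent and with norm at most $\e^{-N}$, then the solutions are global and exhibit modified scattering. As a consequence, randomized small Sobolev data yield almost global solutions with high probability, and global ones under an arbitrarily weak power weight.
\end{abstract}

\maketitle

\section{Introduction}

We study the free surface of a two dimensional ideal fluid of infinite depth, moving irrotationally under gravity, with no surface tension. Our concern is the lifespan of small solutions on the line whose data are not localized in space.

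For localized data the problem is well understood. Wu~\cite{W09} constructed almost global solutions, and Ionescu--Pusateri~\cite{IP} and Alazard--Delort~\cite{AD1,AD2} proved global existence and modified scattering. Much shorter proofs were found by Hunter--Ifrim--Tataru~\cite{HIT} and Ifrim--Tataru~\cite{IT}; the latter paper is our starting point. The hypotheses were later relaxed in \cite{Wa,AIT}. In all these works the data are small in a weighted $L^2$ norm associated to the vector field $t\partial_t+2x\partial_x$, and the solutions decay like $t^{-\frac12}$.

For data of size $\e$ in an unweighted Sobolev space, the following lifespans are known:

(i) $\e^{-2}$, from cubic energy estimates \cite{W09,AD2,HIT};

(ii) $\e^{-3}$, by Wu~\cite{W20}, and in the periodic case by Berti--Feola--Pusateri~\cite{BFP};

(iii) $\e^{-4}$, by Zheng~\cite{Z2}, and then $\e^{-6}$, by Deng--Ionescu--Pusateri~\cite{DIP1}.

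\noindent A conjecture of Ifrim--Tataru~\cite{IT2} predicts $\e^{-8}$. In three dimensions much more is true. There Zheng~\cite{Z3} obtained almost global solutions without weights and global ones with any power weight, and Ifrim--Pineau--Tataru~\cite{IPT} recently removed the weight. The obstruction in two dimensions is that the cubic interaction is focusing, so that small wave packets can form envelope solitons. Here we show that a bound on the Fourier transform of the data is enough to overcome this obstruction.

We use Eulerian coordinates. If $\eta$ is the surface elevation, $\psi$ the trace of the velocity potential and $G(\eta)$ the Dirichlet--Neumann operator, the equations are
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
\end{equation}
Set $\omega(\xi)=|\xi|^{\frac12}$, $\Lambda=\omega(D)$ and $u=\eta+i\Lambda\psi$. Then \eqref{ww} becomes $u_t+i\Lambda u=\cN(u)$, with $\cN$ at least quadratic. It is invariant under the scaling
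\begin{equation}\label{scaling}
u^\tau(t,x)=e^{-2\tau}u(e^\tau t,e^{2\tau}x).
\end{equation}
Our first result places no condition on the phase of $\hat u_0$, and therefore none on the location of the data.

\begin{theorem}[Almost global solutions]\label{t:ag}
For all $N,k\ge1$ there are $s,p_0<\infty$ and $\e_0>0$ with the following property. If $\e\le\e_0$, $p_0\le p\le\infty$ and
\begin{equation}\label{data1}
\|\la\xi\ra^s\hat u_0\|_{L^p}\le\e ,
\end{equation}
then the solution of \eqref{ww} exists for $|t|\le\e^{-N}$, and $\|u(t)-e^{-it\Lambda}u_0\|_{H^k}\lesssim\e^2$ there.
\end{theorem}

For global solutions we add a H\"older bound, which need not be small.

\begin{theorem}\label{t:global}
For all $N,k\ge1$ and $\theta\in(0,1)$ there are $s<\infty$ and $\gamma,\e_0>0$ with the following property. Let $\e\le\e_0$ and
\begin{equation}\label{data2}
\|\la\xi\ra^s\hat u_0\|_{L^\infty}\le\e,\qquad \|\hat u_0\|_{C^\theta}\le\e^{-N}.
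\end{equation}

a) (Global solutions) The solution of \eqref{ww} is global, and
\[
\|u(t)\|_{H^k}\lesssim\e,\qquad \|u(t)\|_{W^{k,\infty}}\lesssim\la t\ra^{-\gamma/2}.
\]

b) (Asymptotic profile) There is a function $\Psi$ with $\|\la\xi\ra^k\Psi\|_{L^2}\lesssim\e$ such that
\[
\big\|\la\xi\ra^k\big(e^{it\omega}\hat u(t)-\Psi e^{ib_0\xi^4|\Psi|^2\log t}\big)\big\|_{L^2}\lesssim t^{-\gamma/2},\qquad t\ge1,
\]
where $b_0$ is a universal real constant.
\end{theorem}

These hypotheses hold for typical Sobolev data. Fix $\chi\in C_0^\infty$ with $\sum_{j\in\mathbb Z}\chi(x-j)=1$, and let $g_j$ be independent random signs or standard Gaussians. Following Murphy~\cite{Mu}, we define the randomization of $u_0$ as $\sum_j g_j\chi(x-j)u_0(x)$.

\begin{corollary}\label{c:random}
Let $N\ge1$ and $\theta>0$. For $s$ large and $\e$ small enough, each of the following holds for the randomized data with probability at least $1-e^{-c/\e}$.

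a) If $\|u_0\|_{H^s}\le\e$, then the solution exists for $|t|\le\e^{-N}$.

b) If $\|\la x\ra^\theta u_0\|_{H^s}\le\e$, then the solution is global and has modified scattering.
\end{corollary}

Thus typical two dimensional waves satisfy a counterpart of Zheng's three dimensional theorem. Random waves of large energy on large tori, a different regime, are studied in \cite{DIP2}. Theorem~\ref{t:ag} also covers all data which are small in $W^{s,1}$, and these yield global solutions as soon as $\|\la x\ra^\theta u_0\|_{L^1}\le\e^{-N}$.

The bound on $\hat u_0$ is the natural borderline. For a packet $u_0=aA(ax)e^{ix}$ with $a\to0$, the $L^p$ norm of $\hat u_0$ is about $a^{1/p}$. The packet follows the focusing cubic NLS on the time scale $a^{-2}$, see \cite{TW}. Hence $p_0$ must grow with $N$ if the conclusion of Theorem~\ref{t:ag} is to hold. Some modulus of continuity is also to be expected in Theorem~\ref{t:global}(b), since for the cubic NLS this asymptotic formula can fail for $L^1$ data \cite{Ch}. We do not treat all small Sobolev data, and our regularity index $s$ is large.

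The proof has three ingredients. The first is a multilinear estimate for waves with bounded spectrum, in the tradition of \cite{Bo,Gr}, which loses only a tiny power of the time. The second is an energy estimate in which the $t^{-\frac12}$ decay is replaced by integrability along slow curves. It combines Alinhac's ghost weight \cite{Al} with Wu's observation \cite{W97,W09} that the coefficient $\fc$ below is quadratic; related local energy bounds appear in \cite{AlIT}. These two give Theorem~\ref{t:ag}. For infinite times, the tiny loss can no longer be absorbed by $\e$. The third ingredient is a nonperturbative bound, in $L^\infty$ on the Fourier side, for the linearization around the asymptotic profile. We apply it to the difference of $u$ and $u^\tau$, which serves as a fractional substitute for the vector field in \cite{IT}.

Section~\ref{s:setup} introduces the normal form and states the three estimates. In Section~\ref{s:boot} we use them to construct the solutions. They are proved in Sections~\ref{s:multi}--\ref{s:energy}. The asymptotic profile and the corollary are obtained in Section~\ref{s:end}. By time reversal we only consider $t\ge0$.

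\section{The bootstrap setup}\label{s:setup}

We write $\|u\|_{X^l}=\|\la\xi\ra^l\hat u\|_{L^\infty}$. The Hilbert transform is normalized by $H\partial=|D|$, and $\Pi_b$ is the paraproduct with $b$. The even bump function $\varphi$ equals $1$ in $[-1,1]$ and is supported in $[-2,2]$. We set
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\quad V=\psi_x-B\eta_x,\quad D_t=\partial_t+V\partial_x,\quad a=1+D_tB,\quad \fc=\frac{D_ta}a-V_x ,
\]
as well as $U=(\eta,\psi-\Pi_B\eta)$ and $\|(w,q)\|_m^2=\|w\|_{H^m}^2+\|\Lambda q\|_{H^m}^2$. We use three known facts.

\medskip
(K1) \emph{Local theory} \cite{W97,La,AD2}. Small smooth data yield a unique solution, which can be continued, with its initial regularity, as long as $\|u\|_{H^{20}}$ stays small. It is a $C^1$ function of the data, with a fixed loss of derivatives.

(K2) \emph{Paralinearization} \cite{AM}, \cite[Introduction, \S\S2--3]{AD2}. The pair $(w,q)=U$ solves
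\begin{equation}\label{para}
w_t+\partial(\Pi_Vw)-|D|q=g_1,\qquad q_t+\Pi_Vq_x+\Pi_aw=g_2 .
\end{equation}
If $1\ll\rho\ll n$ and $\|u\|_{H^{3\rho}}$ is small, then $\|(g_1,g_2)\|_n\lesssim\|U\|_{n-\rho}$. Moreover $\|u\|_{H^{n-1}}\lesssim\|U\|_n$, and $\|(V,B,a-1)\|_{H^l}\lesssim\|u\|_{H^{l+4}}$.

(K3) \emph{Linearization} \cite{La}. If $\dot u=\dot\eta+i\Lambda\dot\psi$ solves the linearized equation, then the pair $\dot U=(w,q)=(\dot\eta,\dot\psi-B\dot\eta)$ solves $w_t+(Vw)_x=G(\eta)q$, $D_tq+aw=0$.
\medskip

We also need a simple lemma on $G(\eta)$. Call a power series in $(u,\bar u)$ without constant term \emph{regular} if, for all $l$ and $1\le i\le4$, its part of degree $\ge i$ is analytic from a ball in $W^{l+C,5}$ into $W^{l,5/i}$. Here and below, derivative losses $C$ do not depend on $l$.

\begin{lemma}\label{l:DN}
a) $G(\eta)\psi$ is regular, and its part of degree $\ge5$ is analytic from a ball in $W^{l+C,5}$ into $X^l$.

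b) If $\|\eta\|_{H^3}$ is small, then $\|(G(\eta)-|D|)\psi\|_{H^l\cap X^l}\lesssim\|\eta\|_{H^{l+3}}\|\psi_x\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $\Phi=\psi_x-iG(\eta)\psi$ and $\Delta=(\eta(x)-\eta(y))/(x-y)$. Since $\Phi/(1+i\eta_x)$ is the trace of the holomorphic velocity, Plemelj's formula gives $\Phi=-iH\Phi+\frac1{\pi i}\partial_x\int\log(1+i\Delta)\Phi(y)\,dy$. Its imaginary part is
\begin{equation}\label{plemelj}
G(\eta)\psi=|D|\psi+\frac1\pi\Re\,\partial_x\int\log(1+i\Delta)\Phi(y)\,dy .
\end{equation}
Expanding the logarithm leads to the operators $S_j\Phi=\int\Delta_1\cdots\Delta_j\Phi\,dy$, where $\Delta_m$ is formed with $\eta_m$. We have $\|(\partial_x^i\Delta)(x,x-z)\|_{L^p_x}\lesssim\la z\ra^{-1}\|\eta\|_{W^{i+1,p}}$. For $j\ge2$, H\"older's inequality then gives
\[
\|\partial^lS_j\Phi\|_{L^p}\lesssim_lC^j\max_{i_1+\dots+i_j=l}\ \prod_{m=1}^j\|\eta_m\|_{W^{i_m+1,p_m}}\|\Phi\|_{L^{p_0}},\qquad\frac1p=\sum_{m=0}^j\frac1{p_m}\le1.
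\]
For $j=1$ the same applies to the kernel $\varphi(x-y)\Delta$. The rest of $S_1\Phi$ is $\eta(\cK*\Phi)-\cK*(\eta\Phi)$, with $\cK=(1-\varphi(z))/z$. Hence the bound persists for $j=1$ and $1<p_0<\infty$, with $X^0$ in place of $L^1$ when $p=1$.

Now solve \eqref{plemelj} by a Neumann series. For (a), use the exponent $5$ for $\psi_x$ and for $i-1$ copies of $\eta$, and $\infty$ for the other copies. When $i=5$, take one of these four copies in the outermost operator. For (b), first get $\|\Phi\|_{L^2}\lesssim\|\psi_x\|_{L^2}$. Then take $p_1=\infty$ or $p_1=2$, and interpolate the norms of $\eta$ between $H^2$ and $H^{l+3}$.
\end{proof}

\subsection{The normal form transformation}
We use the following quadratic change of variable, which goes back to \cite{CHSW}:
\[
v=u+\cB(u),\qquad \cB(u)=\tfrac12|D|(H\eta)^2+i\Lambda H\big(H\eta\,|D|\psi\big).
\]
We write $v^+=v$ and $v^-=\bar v$. A \emph{multiplier of order $l$} is a symbol $M$ with $|\xi^i\partial^iM|\lesssim\la\xi\ra^l$ for $\xi\ne0$ and all $i$.

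\begin{proposition}\label{p:nf}
The function $v$ solves $v_t+i\Lambda v=C_3(v)+C_4(v)+\cR(u)$, where
\[
\widehat{C_j(v)}(\xi)=i\sum_{\iota\in\{\pm\}^j}\int_{\xi_1+\dots+\xi_j=\xi}n_\iota(\xi_1,\dots,\xi_j)\prod_l\widehat{v^{\iota_l}}(\xi_l).
\]

(i) The symbols $n_\iota$ are real and symmetric in the pairs $(\iota_l,\xi_l)$. They are finite sums of terms $|\xi|^{\frac12}e_0(\xi)\prod_le_l(\xi_l)\cdot\mathsf p$. Here each $e_l$ is one of $1,\sgn,\omega,\omega\sgn$, and $\mathsf p$ is a polynomial in the sums of subsets of the $\xi_l$ and in their absolute values.

(ii) If $\|u\|_{W^{l+C,5}}$ is small, then
\[
\|\cR(u)\|_{X^l}\lesssim\|u\|_{W^{l+C,5}}^5,\qquad\|D\cR(u)\dot u\|_{X^l}\lesssim\|u\|_{W^{l+C,5}}^4\|\dot u\|_{W^{l+C,5}}.
\]

(iii) Under the same condition, there are a finite measure $\mathsf m$ and finitely many multipliers $M$ of order $l+C$, independent of $u$, so that
\[
\sum_{i\le l}|\partial^i\fc|\lesssim\sum_M\mathsf m*|M(D)v|^2+\|u\|_{W^{l+C,5}}^5 .
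\]
\end{proposition}

\begin{proof}
By the identity $H(fg-Hf\,Hg)=fHg+gHf$, modulo cubic terms \eqref{ww} reads
\[
\eta_t-|D|\psi=|D|(\psi_xH\eta)-\partial(H\eta\,|D|\psi),\qquad\psi_t+\eta=H(\psi_x|D|\psi).
\]
To first order, $(H\eta)_t=-\psi_x$ and $(|D|\psi)_t=-|D|\eta$. Substituting, we see that $v_t+i\Lambda v$ has no quadratic terms. If $N_3(u)$ and $N_4(u)$ are its cubic and quartic terms, we set $C_3=N_3$ and $C_4=N_4-DN_3\cdot\cB$.

(i) Let $\cA$ be the real algebra generated from $\eta,H\eta,\psi_x,|D|\psi$ by products, $\partial$ and $|D|$. Consider expressions $\eta^*+i\Lambda\psi^*$ with $\eta^*\in\partial\cA+|D|\cA$ and $\psi^*\in\cA+H\cA$. The four generators of such an expression lie in $\cA$, so this class is closed under substitution. It contains $\cB$. It also contains the Taylor terms of $\cN$, by the recursion in \cite{CS}, which can be written as
\[
G(\eta)\psi=|D|\psi-\sum_{j\ge1}\frac{|D|^{j-1}}{j!}\Big(|D|\big(\eta^jG(\eta)\psi\big)+\partial(\eta^j\psi_x)\Big).
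\]
Hence it contains $C_3$ and $C_4$, which gives the form of the symbols. The map $\hat u\mapsto\overline{\hat u}$ reverses time in \eqref{ww} and commutes with $\cB$. Thus it anticommutes with $C_j$, and so the symmetrized symbols $n_\iota$ are real.

(ii) Regular series form an algebra which is preserved by $\partial$, $H$ and $\Lambda$. The part of degree $\ge5$ of a product of two of them is analytic into $W^{l,1}\subset X^l$. Now $\cR$ is the part of degree $\ge5$ of $\cN+D\cB\cdot\cN-C_3(v)-C_4(v)$. Apart from $G(\eta)\psi$, each term here is a multiplier applied to such a product. So (ii) follows from Lemma~\ref{l:DN}(a).

(iii) The function $\fc$ depends analytically on $u$, from $W^{l+C,5}$ into $W^{l,\infty}$, and its Taylor terms lie in $\cA$. To first order $a=1-|D|\eta$, so $a_t=\psi_{xx}=V_x$. Hence $\fc$ has no linear term. Up to a quintic error, $\fc$ is thus an element of $\cA$ with terms of degrees $2$, $3$ and $4$, evaluated at $v$. Since $|D|(1-\partial^2)^{-1}$ has an integrable kernel, each such term is an average of products of translates of derivatives of the generators. We bound all but two factors in $L^\infty$.
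\end{proof}

\subsection{Time blocks and norms}
We fix small absolute constants $1\gg\nu\gg\beta>0$, and then choose
\[
\theta_1=\frac\theta{2N+2},\qquad\gamma=\frac{\beta\theta_1}{100},\qquad\delta\ll\gamma,\qquad\delta^{-1}\ll\rho\ll k\ll n,\qquad s=4n .
\]
For Theorem~\ref{t:ag} take $\theta=\frac12$. Since $k$ may be enlarged, it suffices to prove the theorems with $k-3$ in place of $k$. The number $\e$ is small depending on all these choices.

Let $T_0=0$, $T_1=\e^{-1/\gamma}\ge\e^{-N}$ and $T_{j+1}=T_j^{3/2}$. On a \emph{block} $[t_0,T]=[T_{j-1},T_j]$ we use the scales
\[
\lambda=T^{\delta/4},\qquad\kappa=T^\delta,\qquad K=T^\beta,\qquad L=T^\nu .
\]
We write $X\les X'$ for $X\lesssim T^{C\delta}X'$, where the exponent $C$ is absolute. The exponents in $K^C$ below may depend on $\nu$, while those in $L^C$ do not. We can therefore assume that $K^C\le L^{\frac12}$ and $L^C\le T^{\frac1{100}}$.

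Our main variable is the weighted profile
\[
f=We^{it\omega}\hat v,\qquad W(\xi)=|\xi|^{\frac14}\la\xi\ra^k .
\]
With $f^+=f$ and $f^-(\xi)=\overline{f(-\xi)}$, it solves
\begin{equation}\label{feq}
\partial_tf=\cC_3(f,f,f)+\cC_4(f,f,f,f)+R,
\end{equation}
where the symmetric forms $\cC_j$ are
\begin{equation}\label{form}
\cC_j(g_1,\dots,g_j)=i\sum_\iota\int_{\xi_1+\dots+\xi_j=\xi}e^{it\Omega}\,m_\iota\prod_lg_l^{\iota_l}(t,\xi_l),\qquad\Omega=\omega(\xi)-\sum_l\iota_l\omega(\xi_l).
\end{equation}
Their symbols are
\begin{equation}\label{symb}
m_\iota=n_\iota W(\xi)\prod_l\frac{\varphi(\xi_l/\kappa)}{W(\xi_l)},\qquad|m_\iota|\les|\xi|^{\frac34}\prod_l|\xi_l|^{-\frac14}.
\end{equation}
The remainder $R$ contains $\cR(u)$ and the terms removed by the cutoffs.

Let $I=[t_0,t_*]$ be an initial part of the block. For an interval $J\subset I$ put $\tilde g_J(\sigma,\xi)=\int_Je^{-i\sigma t}g(t,\xi)\,dt$. We define
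\begin{gather*}
\|G\|_Z=\sup_{J,\sigma}\|\tilde G_J(\sigma,\cdot)\|_{L^\infty},\qquad\|g\|_Y=\|g(t_0)\|_{L^\infty}+\|\partial_tg\|_Z,\\
\|g\|_A=\|g\|_{L^\infty_{t,\xi}}+\sup_{J,\xi,\sigma_0}\int_{|\sigma-\sigma_0|\le T^2}|\tilde g_J(\sigma,\xi)|\,d\sigma .
\end{gather*}
Let $h(\sigma)=(|\sigma|+T^{-1})^{-1}$. An integration by parts gives
\begin{equation}\label{major}
|\tilde g_J|\lesssim h(\sigma)\big(|\widetilde{(\partial_tg)}_J|+\|g\|_{L^\infty_t}\big)\lesssim h(\sigma)\|g\|_Y ,
\end{equation}
so $\|g\|_A\les\|g\|_Y$. We return to the physical space by $Sg=\mathcal F^{-1}[e^{-it\omega}W^{-1}\varphi(\xi/\kappa)g]$. Finally, for functions of $(t,x)$ we set
\[
\|z\|_{*,J}=\sup_{|x'(t)|\le\lambda^{-1/3}}\int_J|z(t,x(t))|\,dt,\qquad\|z\|_{LE}^2=\||z|^2\|_{*,I}.
\]

\subsection{The three estimates}
The first one is multilinear.

\begin{proposition}\label{p:multi}
a) Let $\cC$ be a form as in \eqref{form}, with $j=3$ or $4$, whose symbols are supported in $|\xi_l|\le2\kappa$ and bounded by $|\xi|^{\frac12}\prod|\xi_l|^{-\frac12}$. Then
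\[
\|\cC(g_1,\dots,g_j)\|_Z\les\big(\|g_1\|_A+T^{-1}\|g_1\|_Y\big)^{\frac13}\|g_1\|_Y^{\frac23}\prod_{l\ge2}\|g_l\|_Y\les\prod_l\|g_l\|_Y .
\]

b) We have $\|Sg\|_{L^4(I;W^{k,4})}\les\|g\|_Y$ and, for multipliers $M$ of order $2\rho$,
\[
\|M(D)Sg\|_{LE}\les\|g\|_A^{\frac12}\|g\|_Y^{\frac12}+T^{-1}\|g\|_Y\les\|g\|_Y.
\]

c) The bounds which do not involve $A$ remain valid if $L^\infty$ is replaced by $L^p$, $p\ge\delta^{-1}$, in the definition of $Y$ and $Z$.
\end{proposition}

The second one concerns the asymptotic equation $\partial_tF=it^{-1}b|F|^2F$, where
\[
b(\xi)=\frac{6\pi\,n_{++-}(\xi,\xi,-\xi)}{|\omega''(\xi)|W(\xi)^2}=\frac{b_0\,\xi^4}{W(\xi)^2}.
\]
The second equality follows from scaling and reflection symmetry, and $b_0$ is real. We call $F_0$ \emph{admissible} if it is supported in $K^{-1}\le|\xi|\le\kappa$ and satisfies $|F_0|\le C_0\e$ and $|\partial^iF_0|\lesssim_iK^{2i}$, with $C_0$ a fixed large constant. Then we set
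\[
F(t)=F_0e^{ib|F_0|^2\log(t/t_0)},\qquad\cL_Fd=3\cC_3(d,F,F)+4\cC_4(d,F,F,F).
\]
Note that $\|F\|_Y\les1$. In the first block we only allow $F_0=F=0$.

\begin{proposition}\label{p:lin}
Let $F_0$ be admissible.

a) We have $\|M(D)SF\|_{L^\infty}\lesssim\e t^{-\frac12}$ for multipliers $M$ of order $k-1$.

b) The function $F_1=\int_{t_0}^t\big(\cC_3(F,F,F)+\cC_4(F,F,F,F)-\partial_tF\big)$ satisfies $\|F_1\|_Y\les1$ and $\|F_1\|_A\les K^{-\frac14}$.

c) If $d\in Y$ solves $\partial_td=\cL_Fd+G$, then
\begin{gather}
\|d\|_Y\les\|d(t_0)\|_{L^\infty}+\|G\|_Z,\label{lin1}\\
\|d(t)-d(t')\|_{L^\infty}\les K^{-\frac14}\|d\|_Y+\|G\|_Z\qquad\text{for }|t-t'|\le t/K.\label{lin2}
\end{gather}
\end{proposition}

The third one controls the high frequencies.

\begin{proposition}\label{p:energy}
Let $(m,\mu)$ be either $(n,\lambda)$ or $(n-\rho,\lambda^2)$, and let $\e_1$ be small depending on $n$. Assume that in an interval $J=[t_1,t_2]\subset I$ we have
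\[
\|u\|_{H^{k-1}}\le\e_1,\qquad\|V\|_{W^{1,\infty}}\le\lambda^{-\frac12},\qquad\sum_{i\le\rho+2}\|\partial^i\fc\|_{*,J}\le\e_1 .
\]
Let $(w,q)$ be a real, sufficiently smooth solution of \eqref{para} in $J$, with
\[
\|(w,q)\|_\rho\le T,\qquad\|(w,q)\|_m\le\mu^m,\qquad\|(g_1,g_2)\|_m\lesssim T\mu^{m-\rho}.
\]
Then $\|(w,q)(t)\|_m\le2\|(w,q)(t_1)\|_m+\mu^{m-\rho/2}$ in $J$.
\end{proposition}

\section{Closing the bootstrap}\label{s:boot}

\subsection{A single block}
For a solution $\dot u$ of the linearized equation, we denote by $\dot v$ and $\dot f$ the corresponding variations of $v$ and $f$.

\begin{proposition}\label{p:block}
Let $F_0$ be admissible, and assume that at time $t_0$
\begin{equation}\label{start}
\|f-F_0\|_{L^\infty}\lesssim T^{-\gamma},\quad\|u\|_{H^{k-1}}\lesssim\e,\quad\|u\|_{W^{k-1,5}}\les T^{-\frac{2\gamma}3},\quad\|U\|_n\le\lambda^{\frac{2n}3}.
\end{equation}

a) The solution exists in $[t_0,T]$, where it satisfies $\|f\|_Y\les1$ and
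\begin{gather}
\|f-F\|_{L^\infty}\les T^{-\gamma},\quad\|u\|_{H^{k-1}}\lesssim\e,\quad\|u\|_{W^{k-1,5}}\les T^{-\gamma},\quad\|U\|_n\le\lambda^n,\label{finish}\\
|f(t,\xi)-f(t_0,\xi)|\les|\xi|^{\frac14},\qquad\|f(t)-f(t')\|_{L^\infty}\les T^{-2\gamma}\ \text{ for }|t-t'|\le t/K.\label{cont}
\end{gather}
In the first block we also have $\|f(t)-f(0)\|_{L^\infty}\les T^{-3\gamma}$.

b) Let $m=n-\rho$. If $\|\dot f\|_{L^\infty}\le T^{\gamma/3}$ and $\|\dot U\|_m\le\lambda^{4m/3}$ at time $t_0$, then $\|\dot f\|_{L^\infty}\le T^{\gamma/2}$ and $\|\dot U\|_m\le\lambda^{2m}$ in $[t_0,T]$.
\end{proposition}

\begin{proof}
a) Write $f=F+F_1+r$. As $\partial_tf$ is locally bounded, $\|r\|_Y$ is continuous in $t_*$. By (K1), it suffices to improve the following bootstrap assumptions in $I$:
\begin{equation}\label{boot}
\|r\|_Y\le T^{-\frac{3\gamma}4},\quad\|u\|_{H^{k-1}}\le\e^{\frac12},\quad\|u\|_{W^{k-1,5}}\le T^{-\frac\gamma2},\quad\|U\|_n\le\lambda^n .
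\end{equation}

\smallskip
{\bf A. The remainder.} Since $\kappa=\lambda^4$, the frequencies above $\kappa$ in $u$ and $v$ are $O(T^{-200})$ in $H^{k+C}$. Hence for $p=2,5$ we have $\|u\|_{W^{k+C,p}}\les\|u\|_{W^{k-1,p}}+T^{-200}$. Also
\[
\|\cB(u)\|_{W^{k-1,p}}\lesssim\|u\|_{W^{k+2,5}}\|u\|_{W^{k+2,p}}\les T^{-\gamma/2}\|u\|_{W^{k-1,p}}+T^{-200}.
\]
It follows that
\begin{equation}\label{uv}
\|u\|_{W^{k-1,p}}\le2\|Sf\|_{W^{k-1,p}}+T^{-100},\qquad p=2,5 .
\end{equation}
Trivially $\|Sg\|_{H^k\cap W^{k,\infty}}\les\|g\|_{L^\infty}$. For each of $F$, $F_1$ and $r$ we interpolate the $L^\infty$ bound with the $L^2_x$ bound, and with the $L^4_{t,x}$ bound. Using Propositions~\ref{p:multi}(b) and \ref{p:lin}(a),(b) we obtain
\begin{equation}\label{L5}
\|u\|_{L^\infty W^{k+C,5}}+\|u\|_{L^5W^{k+C,5}}\les T^{-\gamma}+\|r\|_Y .
\end{equation}
Then Proposition~\ref{p:nf}(ii) yields
\begin{equation}\label{Rbound}
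\int_I\||\xi|^{-\frac14}\la\xi\ra^2R\|_{L^\infty}\,dt\le T^{-3\gamma}.
\end{equation}

\smallskip
{\bf B. The profile.} By \eqref{feq} we have $\partial_tr=\cL_Fr+G$. Here $G$ consists of $R$, of terms with a factor $F_1$, and of terms with at least two factors $r$. Proposition~\ref{p:multi}(a) gives
\[
\|G\|_Z\les T^{-3\gamma}+K^{-\frac1{12}}+\|r\|_Y^2 .
\]
So \eqref{lin1} implies $\|r\|_Y\les T^{-\gamma}$, and then $\|G\|_Z\les T^{-2\gamma}$. The second bound in \eqref{cont} follows from \eqref{lin2}. The first one follows from \eqref{Rbound} and from Proposition~\ref{p:multi}(a) applied to $|\xi|^{-\frac14}\cC_j$. In the first block $f=r$, and we get $\|\partial_tf\|_Z\les T^{-3\gamma}=\e^3$. In the later blocks $T^{-\gamma}\le\e^{\frac32}$. In both cases $\|f\|_{L^\infty}\lesssim\e$. With \eqref{uv} and \eqref{L5}, this proves the first three bounds in \eqref{finish}.

\smallskip
{\bf C. The energy.} Let $J=I$ in the first block. In the later blocks let $J\subset I$ be any interval of the form $[t_1,t_2]$ with $t_2\le2t_1$. By Propositions~\ref{p:nf}(iii), \ref{p:multi}(b) and \ref{p:lin}(a),(b), and by \eqref{L5},
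\[
\sum_{i\le\rho+2}\|\partial^i\fc\|_{*,J}\lesssim\e^2+T^{-\gamma}.
\]
Also $\|V\|_{W^{1,\infty}}\lesssim T^{-\gamma/2}$. By (K2) and interpolation, Proposition~\ref{p:energy} applies to $U$. Using it at most $\log_2T$ times gives $\|U\|_n\le T(\lambda^{2n/3}+\lambda^{n-\rho/2})\le\frac12\lambda^n$. This closes \eqref{boot}.

\medskip
b) We bootstrap the bounds $\|\dot f\|_Y\le T^{\gamma/2}$ and $\|\dot U\|_m\le\lambda^{2m}$. The frequencies above $\kappa$ are again negligible. As in Step A, we get $\|\dot u\|_{L^\infty H^{k+C}}+\|\dot u\|_{L^5W^{k+C,5}}\les T^{\gamma/2}$. Differentiating \eqref{feq} gives $\partial_t\dot f=\cL_F\dot f+\dot G$, where
\[
\|\dot G\|_Z\les\big(K^{-\frac1{12}}+\|r\|_Y+T^{-4\gamma}\big)T^{\gamma/2}\les1 .
\]
Hence $\|\dot f\|_Y\les T^{\gamma/3}$ by \eqref{lin1}. By (K3), the pair $\dot U$ solves \eqref{para} with
\[
g_1=(G(\eta)-|D|)q-\partial(V-\Pi_V)w,\qquad g_2=-(V-\Pi_V)q_x-(a-\Pi_a)w .
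\]
Lemma~\ref{l:DN}(b) gives $\|(g_1,g_2)\|_m\lesssim\lambda^n\|\dot U\|_2\le T\lambda^{2(m-\rho)}$. We conclude as in Step C, now with $\mu=\lambda^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ag}}
For $p=\infty$, the data satisfy \eqref{start} in the first block. Proposition~\ref{p:block}(a) gives existence up to $T_1\ge\e^{-N}$, with $\|f(t)-f(0)\|_{L^\infty}\le\e^2$. For $\delta^{-1}\le p<\infty$, the same proof applies with $L^p$ in place of $L^\infty$ as the norm for profiles. Indeed $F=F_1=0$ and $\cL_F=0$, so the $A$ norm is never used, and Proposition~\ref{p:multi}(c) supplies the required bounds. Since $\|\la\xi\ra^{k-1}W^{-1}g\|_{L^2}\lesssim\|g\|_{L^p}$ and $\|\cB(u)\|_{H^{k-3}}\lesssim\e^2$, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{t:global}(a)}
For $1\le\varrho\le2$, let $\cD(\varrho)$ be the convex set of data with
\[
\|u_0\|_{X^{2n}}\le\varrho\e,\qquad\|u_0^\tau-u_0\|_{X^{2n}}\le\varrho|\tau|^{\theta_1}\quad\text{for }|\tau|\le1 .
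\]
Data satisfying \eqref{data2} belong to $\cD(1)$, because
\[
\min\big(\e\la\xi\ra^{-4n},\e^{-N}|\tau\xi|^\theta\big)\le\e^{\frac12}|\tau|^{\theta_1}\la\xi\ra^{-2n}.
\]
Scaling by $\tau$ increases $\varrho$ by a factor of at most $1+C|\tau|$. We set $\varrho_j=\prod_{i>j}(1+CT_i^{-\beta})\le2$.

We prove by induction on $j$ that, for all data in $\cD(\varrho_j)$, the hypothesis \eqref{start} holds in each of the first $j$ blocks, with $\|F_0\|_{L^\infty}\le\|f(t_0)\|_{L^\infty}$. This is clear for $j=1$. Assume it for $j$, and let $u_0\in\cD(\varrho_{j+1})$. Put $T=T_j$, and mark the parameters of the next block by primes. The last three bounds in \eqref{start} follow from \eqref{finish}. Summing the first bound in \eqref{finish} over the blocks after the first gives
\[
\|f(T)\|_{L^\infty}\le\|f(0)\|_{L^\infty}+\e\le C_0\e .
\]
It remains to approximate $f(T)$ by an admissible function. We consider three ranges.

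\smallskip
(i) If $|\xi|\le2/K'$, then summing the first bound in \eqref{cont} gives $|f(T,\xi)|\les|\xi|^{\frac14}\le T^{-2\gamma}$.

\smallskip
(ii) Let $|\xi|\ge\kappa$. By interpolation, $\|u\|_{H^{2k+C}}\lesssim\lambda^{2k+2C+2}$ in $[0,T]$. By Lemma~\ref{l:DN}(b), this norm controls $\cN(u)$ and $\cB(u)$ in $X^{2k}$. Duhamel's formula gives
\[
|f(T,\xi)|\lesssim T\lambda^{2k+2C+2}\kappa^{1-k}\le T^{-100}.
\]

(iii) For the remaining frequencies we use scaling. Let $-1/K'\le\tau\le0$. The segment from $u_0$ to $u_0^\tau$ lies in $\cD(\varrho_j)$. Along it we iterate Proposition~\ref{p:block}(b), for linearized data with $\|\dot u_0\|_{X^{2n}}\le1$; its conclusion in one block is its hypothesis in the next. Integrating along the segment, we see that the profile $f^\tau$ of $u^\tau$ satisfies
\[
\|f^\tau(T)-f(T)\|_{L^\infty}\lesssim T^{\gamma/2}|\tau|^{\theta_1}\le T^{-2\gamma}.
\]
On the other hand, $f^\tau(T,\xi)=(1+O(\tau))f(e^\tau T,e^{-2\tau}\xi)$ by \eqref{scaling}. With the second bound in \eqref{cont} we conclude that
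\[
|f(T,e^{-2\tau}\xi)-f(T,\xi)|\les T^{-2\gamma}.
\]

Now let $\varphi_1$ be a smooth probability density supported in $[-1,0]$, and set
\[
F_0'(\xi)=(1-\varphi(K'\xi))\,\varphi(2\xi/\kappa')\int f(T,e^{-2\tau}\xi)\,K'\varphi_1(K'\tau)\,d\tau .
\]
This function is admissible in the next block, and is bounded by $\|f(T)\|_{L^\infty}$. By (i)--(iii) we have $\|f(T)-F_0'\|_{L^\infty}\les T^{-2\gamma}$, which is better than the required $(T')^{-\gamma}=T^{-3\gamma/2}$. The induction is complete, and \eqref{finish} gives the bounds in the theorem. \qed

\section{Multilinear bounds}\label{s:multi}

Here we prove Proposition~\ref{p:multi}. All input frequencies are restricted to $|\xi_l|\le2\kappa$, and we write $p_l=\iota_l\omega(\xi_l)$.

\begin{lemma}\label{l:core}
Let $0\le g(\sigma,\xi)\le h(\sigma)$ and $\int_{|\sigma|\le T^2}g\,d\sigma\le\alpha$ for all $\xi$, where $T^{-1}\le\alpha\lesssim\log T$. Then
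\[
\int_{\xi_1+\xi_2+\xi_3=\xi}g(\sigma+p_1+p_2+p_3,\xi_1)\prod_l|\xi_l|^{-\frac12}\les|\xi|^{-\frac12}\min(\alpha^{\frac13},\la\sigma\ra^{-1}).
\]
\end{lemma}

\begin{proof}
For $|\sigma|\ge10\sqrt\kappa$, the bound $\la\sigma\ra^{-1}$ follows from $g\le h$. So it suffices to prove the bound $\alpha^{\frac13}$ for $|\sigma|\le T$. We may then assume that $\int g\,d\sigma\le\alpha$.

Fix the signs of the frequencies, so that $\xi_l=\pm p_l^2$ and $|\xi_l|^{-\frac12}|d\xi_l|=2|dp_l|$. For fixed $p_1$ put $\zeta=\xi-\xi_1$ and $c=\sigma+p_1$. The remaining integral is
\[
\mathcal I(p_1)=\int g(c+\tau,\xi_1)D(\tau)\,d\tau ,
\]
where $D$ is the density of $\tau=p_2+p_3$ on the curve $\xi_2+\xi_3=\zeta$.

\smallskip
(i) If $\xi_2\xi_3<0$, then $|\zeta|=|\tau||p_2-p_3|$. Hence $D\lesssim|\tau|^{-1}$, with support in $|\zeta|\kappa^{-\frac12}\lesssim|\tau|\lesssim\kappa^{\frac12}$, and
\[
\mathcal I\lesssim\min\Big(\frac{\alpha\sqrt\kappa}{|\zeta|},\,T\log\big(2+\frac\kappa{|\zeta|}\big)\Big)\les\alpha^{\frac13}|\zeta|^{-1+\frac\delta2}.
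\]
We conclude using $\int|\xi\mp p_1^2|^{-1+\delta/2}dp_1\lesssim|\xi|^{-\frac12+\frac\delta2}$.

\smallskip
(ii) If $\xi_2\xi_3>0$, put $\tau_0=\sqrt{2|\zeta|}$. Then
\[
D\lesssim(\tau_0^2-\tau^2)_+^{-\frac12}\lesssim\tau_0^{-\frac12}\sum_\pm|\tau\mp\tau_0|^{-\frac12}.
\]
Let $x=|c\pm\tau_0|$ and $\vartheta=\frac12\min(\alpha,1)$, and consider $\int g(c+\tau,\xi_1)|\tau\mp\tau_0|^{-\frac12}d\tau$. The region $|\tau\mp\tau_0|\ge\vartheta x$ contributes at most $\alpha(\vartheta x)^{-\frac12}$. In its complement $g\le2/x$, which contributes $O(\vartheta^{\frac12}x^{-\frac12})$. Since $\tau_0x\gtrsim\min(|c^2-\tau_0^2|,\tau_0^2)$, we get
\[
\mathcal I\les\alpha^{\frac12}\sum_q|q|^{-\frac12},\qquad q\in\{\zeta,\ c^2+2\zeta,\ c^2-2\zeta\}.
\]
We also have $\mathcal I\lesssim T$, so $\mathcal I\les\alpha^{\frac13}\sum_q|q|^{-\frac12+\delta}$. Each $q$ is a quadratic polynomial in $p_1$ whose leading coefficient has modulus at least $1$. Therefore $\int|q|^{-\frac12+\delta}dp_1\les1$, which suffices as $|\xi|\le6\kappa$.
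\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:multi}]
a) Normalize $\|g_l\|_Y=1$, and let $\alpha=\|g_1\|_A+T^{-1}$. The transform $\tilde\cC_J(\sigma,\xi)$ is the integral of the symbol against the convolution of the functions $\widetilde{(g_l^{\iota_l})}_J$, evaluated at $\sigma-\Omega$. By \eqref{major}, the convolution of the factors with $l\ge2$ is bounded by a multiple of $h_1(\sigma)=h(\sigma)\log^3(2+T|\sigma|)$. For $j=3$ the lemma gives
\[
|\tilde\cC_J(\sigma,\xi)|\les\int h_1(\sigma-\sigma')\min(\alpha^{\frac13},\la\sigma'\ra^{-1})\,d\sigma'\les\alpha^{\frac13}.
\]
In the region $|\sigma'|\ge T^2$ we used $\|h_1\|_{L^2}\lesssim T^{\frac12}$. For $j=4$ we apply the lemma with $\xi_4$ fixed, and then use $|\xi|^{\frac12}\int|\xi-\xi_4|^{-\frac12}|\xi_4|^{-\frac12}d\xi_4\les1$.

\smallskip
b) For $l\le k$, the integral $\iint|\partial^lSg|^4$ is a quadrilinear expression of the same type at $(\sigma,\xi)=(0,0)$, with symbol $O(\prod|\xi_l|^{-\frac14})$. The above argument leaves us with $\int|\xi_4|^{-\frac34}d\xi_4\les1$.

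For the $LE$ bound, frequencies above $\lambda^{\frac12}$ are negligible, since $k\gg\rho\gg\delta^{-1}$. Let $z=e^{-it\Lambda}z_0$ have spectrum in $[0,\lambda^{\frac12}]$; negative frequencies are symmetric. Then $z_{tt}=iz_x$, so
\[
\frac d{dt}\int_{-\infty}^{x(t)}\Im(\bar zz_t)\,dx=\Big(\frac12|z|^2+x'(t)\Im(\bar zz_t)\Big)(t,x(t)).
\]
Let $C_*<\infty$ be the best constant in $\|z\|_{LE}\le C_*\|z_0\|_{L^2}$ for such waves. As $z_t$ is a wave of the same kind, we obtain $\frac12C_*^2\le2\lambda^{\frac14}+\lambda^{\frac14-\frac13}C_*^2$. Hence $C_*\les1$.

Now write $g$ in $I$ as the inverse transform of $\tilde g_I$. The part with $|\sigma|\le T^2$ yields a superposition of modulated free waves, of total size
\[
\int_{|\sigma|\le T^2}\|MW^{-1}\tilde g_I\|_{L^2_\xi}\,d\sigma\les\Big(\sup_\xi\int_{|\sigma|\le T^2}\frac{|\tilde g_I|^2}h\,d\sigma\Big)^{\frac12}\lesssim\|g\|_A^{\frac12}\|g\|_Y^{\frac12}.
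\]
The other part is $O(T^{-1}\|g\|_Y)$ in $L^\infty_\xi L^2_t$, so its contribution has this size in $L^2_tL^\infty_x$.

\smallskip
c) Insert one more factor $1_J(t)$, whose transform is $O(h)$. Then
\[
|\tilde\cC_J(\sigma,\cdot)|\lesssim\sum_\iota\int\mathcal M_{\sigma-\sigma_1-\dots-\sigma_j}\big(|\widetilde{(g_1^{\iota_1})}_J(\sigma_1)|,\dots,|\widetilde{(g_j^{\iota_j})}_J(\sigma_j)|\big)\,d\sigma_1\cdots d\sigma_j,
\]
where $\mathcal M_\sigma$ is the form in $\xi$ with symbol $h(\sigma-\Omega)|m_\iota|$. By the lemma with $g=h$, its norm on $L^\infty$ is $\les\la\sigma\ra^{-1}$. By Young's inequality, its norm on $L^8$ is $\les T\la\sigma\ra^{-1}$. By interpolation, its norm on $L^p$ is $\les\la\sigma\ra^{-1}$, and we integrate in the $\sigma_l$ as before. The $L^4$ bound follows in the same way. In the $LE$ bound we use directly $\|MW^{-1}\tilde g_I(\sigma)\|_{L^2_\xi}\lesssim h(\sigma)\|g\|_Y$, together with Bernstein's inequality for $|\sigma|\ge T^2$.
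\end{proof}

\section{The linearization around the asymptotic profile}\label{s:lin}

Here we prove Proposition~\ref{p:lin}. It is trivial in the first block, so we assume $t_0=T^{\frac23}$. We first reduce $\cL_F$ to a pseudodifferential model, and then solve the model by an ODE at the level of symbols. We repeatedly use the inequality
\begin{equation}\label{convex}
|\omega'(\xi)-\omega'(\xi')|\gtrsim\kappa^{-\frac32}|\xi-\xi'|,\qquad0<|\xi|,|\xi'|\lesssim\kappa .
\end{equation}

Part (a) follows from stationary phase. The leading term is bounded by a multiple of $t^{-\frac12}\sup|\omega''|^{-\frac12}|MW^{-1}F|\lesssim\e t^{-\frac12}$, and the error is $O(K^Ct^{-\frac32})$.

\subsection{Reduction to a model}
Normalize $\|d\|_Y=1$. We call an error \emph{acceptable} if it has the form $G_1+G_2$, with
\begin{equation}\label{acc}
\|G_1\|_Z\les K^{-\frac14},\qquad\Big\|\int_{t_0}^tG_2\Big\|_A\lesssim T^{-\frac12}.
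\end{equation}
In particular, errors of pointwise size $t^{-\frac54}$ are acceptable.

\medskip
{\bf A. Smoothing the symbols.} We mollify the locally Lipschitz factors $\mathsf p$ in Proposition~\ref{p:nf}(i) on the scale $K^{-1}$, and multiply by $(1-\varphi(K\xi))\prod(1-\varphi(K\xi_l))$. This can be done keeping the symbols real and symmetric. By \eqref{symb}, it changes $m_\iota$ by $\les K^{-\frac14}|\xi|^{\frac12}\prod|\xi_l|^{-\frac12}$. The resulting error is acceptable by Proposition~\ref{p:multi}(a). From now on $m_\iota$ is the smoothed symbol. All frequencies are at least $K^{-1}$, and each derivative of $m_\iota$ or $F$ costs at most $K^C$. On the diagonal we have
\begin{equation}\label{diag}
\frac{|m_{++-}(\xi,\xi,-\xi)|}{|\omega''(\xi)|}\lesssim1,\qquad\Big|\frac{6\pi\,m_{++-}(\xi,\xi,-\xi)}{|\omega''(\xi)|}-b(\xi)\Big|\les K^{-\frac14},\qquad|\xi|\le\kappa .
\end{equation}

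\medskip
{\bf B. Kernel bounds.} Integrating out the factors $F$, we will write each term of $\cL_Fd$ as
\[
G=\int e^{it\Omega(\xi,\zeta)}\cK(t,\xi,\zeta)\,d^{\iota}(t,\xi-\zeta)\,d\zeta .
\]
Let $\|\cK\|_{BV}=\sup_t|\cK|+\int|\partial_t\cK|\,dt$. By \eqref{major} and an integration by parts,
\begin{equation}\label{BV}
|\tilde G_J(\sigma,\xi)|\lesssim\int h(\sigma-\Omega)\|\cK\|_{BV}\,d\zeta .
\end{equation}
By Plancherel's theorem and the first inequality in \eqref{major}, we have $\|\int_{t_0}^tG\|_A\les\sup_{J,\xi}\int h|\tilde G_J|\,d\sigma$. Since $(h*h)(\Omega)\les K$ for $|\Omega|\ge K^{-1}$, we conclude that
\begin{equation}\label{nonres}
G\text{ is acceptable if }\quad|\Omega|\ge K^{-1}\quad\text{and}\quad\int\|\cK\|_{BV}\,d\zeta\lesssim L^2t_0^{-1}.
\end{equation}

Next consider $j=2$ or $3$ factors $F^{\iota_l}$ with $e=\sum\iota_l\ne0$. On the plane $\sum\xi_l=\zeta$, the phase $\sum\iota_l\omega(\xi_l)$ has the single critical point $\iota_l\xi_l=\zeta/e$. Its Hessian there is $\omega''(\zeta/e)\sum\iota_lx_l^2$ restricted to $\sum x_l=0$, which is nondegenerate because $e\ne0$. Elsewhere its gradient is bounded from below by \eqref{convex}. Stationary phase gives
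\begin{equation}\label{sp}
\int_{\sum\xi_l=\zeta}e^{-it\sum\iota_l\omega(\xi_l)}\,m\prod_lF^{\iota_l}=t^{-\frac{j-1}2}e^{-ite\omega(\zeta/e)}\cK_0(t,\xi,\zeta)+O(t^{-10}),
\end{equation}
where $\cK_0$ is a finite part of the expansion, and $|\cK_0|+|t\partial_t\cK_0|\lesssim K^C$. Together with the factor $d^\iota$, this produces the phase
\[
\Omega=\omega(\xi)-\iota\omega(\xi-\zeta)-e\omega(\zeta/e),\qquad|\partial_\zeta\Omega|\gtrsim\kappa^{-\frac32}\big|e\xi-(e+\iota)\zeta\big|.
\]
This phase has a bounded number of intervals of monotonicity. If $e+\iota\ne0$, its only critical point is $\zeta_*=e\xi/(e+\iota)$. If $e+\iota=0$, then $|\partial_\zeta\Omega|\ge K^{-2}$.

\medskip
{\bf C1. Quartic terms.} Here $j=3$ and $e$ is odd. Separating the region $|\zeta-\zeta_*|\le T^{-\frac12}$, we get $\int h(\sigma-\Omega)\,d\zeta\lesssim K^CT^{\frac12}$. Then \eqref{BV} gives $\|G\|_Z\lesssim K^CT^{\frac12}t_0^{-1}$, which is acceptable.

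\medskip
{\bf C2. Cubic terms in which the factors $F$ have equal signs.} Here $e=\pm2$. Put $\alpha=\zeta-\zeta_*$, and split the kernel $t^{-\frac12}\cK_0$ using the cutoff $\varphi(\sqrt t\alpha/L)$.

The outer part is supported in $t\ge L^2\alpha^{-2}$. Hence
\[
\|\cK\|_{BV}\lesssim K^CL^{-1}|\alpha|\lesssim K^CL^{-1}|\partial_\zeta\Omega| .
\]
By \eqref{BV} its $Z$ norm is $\les K^CL^{-1}$, which is acceptable.

In the inner part, $\Omega$ is within $K^CL^2/t$ of $\omega(\xi)-(e+\iota)\omega(\xi/(e+\iota))$. Unless $e+\iota=1$, this has modulus $\gtrsim\omega(\xi)\ge K^{-\frac12}$, and \eqref{nonres} applies. There remains the case $e=2$, $\iota=-1$. Then $\Omega=\omega''(\xi)\alpha^2/4+O(K^C|\alpha|^3)$, and we may replace $\cK_0$ by its leading term at $\alpha=0$. Up to $O(L^5t^{-\frac32})$ we obtain
\begin{equation}\label{Qterm}
t^{-\frac12}q_0(t,\xi)\int\varphi(\sqrt t\alpha/L)e^{it\omega''(\xi)\alpha^2/4}\,\bar d(t,\xi+\alpha)\,d\alpha,\qquad q_0=c\,\frac{m_{++-}(\xi,\xi,-\xi)}{|\omega''(\xi)|^{\frac12}}F(t,\xi)^2,
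\end{equation}
where $c$ is a numerical constant.

\medskip
{\bf C3. Cubic terms in which the factors $F$ have opposite signs.} Here $\Omega=\omega(\xi)-\iota\omega(\xi-\zeta)$, and
\[
\cK=6i\int e^{-it(\omega(\xi')-\omega(\xi'-\zeta))}m_{\iota+-}(\xi-\zeta,\xi',\zeta-\xi')F(t,\xi')\overline{F(t,\xi'-\zeta)}\,d\xi' .
\]
By \eqref{convex} and integration by parts, $|\cK|+|t\partial_t\cK|\lesssim K^C\la t\zeta\ra^{-10}$. If $\iota=-1$, then \eqref{nonres} applies. If $\iota=1$, we linearize the phase in $\zeta$, and set $\zeta=0$ in the amplitude. The new kernel obeys the same bound. Separating the region $|\zeta|\le t^{-\frac{11}{12}}$, we see that the error is $O(K^Ct^{-\frac74})$. With $\alpha=-\zeta$ we are left with
\begin{equation}\label{Pterm}
6i\iint e^{it\alpha(\omega'(\xi')-\omega'(\xi))}m_{++-}(\xi,\xi',-\xi')|F_0(\xi')|^2\,d(t,\xi+\alpha)\,d\xi'd\alpha .
\end{equation}
We have shown that $\cL_Fd=\cL d$ up to an acceptable error, where $\cL d$ is the sum of \eqref{Qterm} and \eqref{Pterm}.

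\medskip
{\bf D. Proof of part (b).} The $Y$ bound follows from Proposition~\ref{p:multi}(a). For the $A$ bound it suffices to show that the integrand in $F_1$ is acceptable. The quartic term is covered by C1, with $d=F$. To the cubic term we apply \eqref{sp} with $j=3$ and $\zeta=\xi$. The terms with $e\ne1$ have the form $t^{-1}e^{it\Omega}\cK_0$ with $|\Omega|\ge K^{-1}$, and are acceptable as in \eqref{nonres}. For $e=1$ the Hessian has signature zero, and the three terms add up to
\[
\frac{6\pi i\,m_{++-}(\xi,\xi,-\xi)}{t|\omega''(\xi)|}|F|^2F+O(K^Ct^{-2}).
\]
By \eqref{diag}, this equals $\partial_tF$ up to an acceptable error.

\subsection{The model evolution}
For a symbol $\mathsf a(t,y,\xi)=\int e^{iy\alpha}\check{\mathsf a}(t,\alpha,\xi)\,d\alpha$ we define
\[
\Op(\mathsf a)g(t,\xi)=\int\check{\mathsf a}(t,\alpha,\xi)g(t,\xi+\alpha)\,d\alpha .
\]
Then $t\cL d=\Op(iP(y/t,\xi))d+\Op(Q(t,y/\sqrt t,\xi))\bar d$, where
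\begin{gather*}
P(z,\xi)=12\pi\frac{m_{++-}(\xi,\xi',-\xi')|F_0(\xi')|^2}{|\omega''(\xi')|}\quad\text{with }\omega'(\xi')=\omega'(\xi)-z,\\
Q(t,z,\xi)=q_0(t,\xi)\int\varphi(\alpha/L)e^{i\omega''(\xi)\alpha^2/4+iz\alpha}\,d\alpha .
\end{gather*}
The function $P$ is real, and $|P|\les1$. By van der Corput's lemma and \eqref{diag}, we have $|Q|+|t\partial_tQ|\lesssim\e^2$. Both are Schwartz functions of $z$. The finitely many seminorms that we use, including those of their $\partial_\xi$ and $t\partial_t$ derivatives, are $O(L^C)$.

On $\mathbf d=(d,\bar d)$ the operator $\cL$ acts as $\Op(\mathbf M)$, where $\mathbf M=t^{-1}\big(\mathbf P(y/t)+\mathbf Q(t,y/\sqrt t)\big)$ and
\[
\mathbf P(z)=\begin{pmatrix}iP(z)&0\\0&-iP(-z)\end{pmatrix},\qquad\mathbf Q(t,z)=\begin{pmatrix}0&Q(t,z)\\\overline{Q(t,-z)}&0\end{pmatrix}.
\]
For each $(y,\xi)$, let $E$ solve $\partial_tE=\mathbf ME$ in $[t_0/2,2T]$, with $E(t_0)=\mathrm{Id}$. Since $\mathbf P$ is skew-Hermitian, we have $|E^{\pm1}|\le T^{C\e^2}\le T^\delta$. The key point is that $y\partial_y\mathbf M$ is almost a time derivative:
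\[
y\partial_y\mathbf M=-\frac d{dt}\Big[\mathbf P(y/t)+2\mathbf Q(t,y/\sqrt t)\Big]+2(\partial_t\mathbf Q)(t,y/\sqrt t).
\]
We insert this in $y\partial_yE=E\int_{t_0}^tE^{-1}(y\partial_y\mathbf M)E\,dt'$ and integrate by parts. This gives
\begin{equation}\label{Esharp}
|E^{\pm1}|+|t\partial_tE^{\pm1}|+|y\partial_yE^{\pm1}|\les1 .
\end{equation}
Without integrating by parts we get the cruder bounds
\begin{equation}\label{Ecrude}
\big|(t\partial_t)^i(\la y\ra\partial_y)^{i'}\partial_y^j\partial_\xi^l(E^{\pm1}-\mathrm{Id})\big|\lesssim L^CT^{-\frac j3}\la y/T\ra^{-1},\qquad i+i'\le2,\quad j+l\le1 .
\end{equation}
The symbol $t\mathbf M$ satisfies \eqref{Ecrude} as well.

Fix a cutoff in $t$ which equals $1$ in $[t_0,T]$, is supported in $[t_0/2,2T]$, and is smooth on dyadic scales. Let $\|\mathsf a\|_{\cW}$ be the supremum over $\xi$ of the total mass of the $(t,y)$ Fourier transform of $\mathsf a$ times this cutoff. For each $\xi$, the function $\Op(\mathsf a)g$ is an average of time modulations of the functions $g(\cdot,\xi+\alpha)$. Hence $\Op(\mathsf a)$ has norm $O(\|\mathsf a\|_{\cW})$ in $Z$, in $A$, and in $L^\infty$ at fixed time. The mean value theorem in $\xi$ shows that, in the same spaces,
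\[
\|\Op(\mathsf a)\Op(\mathsf a')-\Op(\mathsf a\mathsf a')\|\lesssim\|\partial_y\mathsf a\|_{\cW}\|\partial_\xi\mathsf a'\|_{\cW}.
\]

To estimate the $\cW$ norms, decompose dyadically in $t$ and $\la y\ra$, rescale each rectangle to unit size, and use $H^{1+\delta}(\mathbb R^2)\subset\mathcal FL^1$. There are $O(\log^2T)$ rectangles with $|y|\le T^2$. On these we interpolate between \eqref{Esharp} and \eqref{Ecrude}. The others are summed using \eqref{Ecrude}. We obtain
\[
\|E^{\pm1}\|_{\cW}\les1,\qquad T^{\frac13}\|\partial_yE^{\pm1}\|_{\cW}+\|\partial_\xi E^{\pm1}\|_{\cW}+\|t\mathbf M\|_{\cW}+\|t\partial_\xi\mathbf M\|_{\cW}\lesssim L^C .
\]
Thus the composition errors for the pairs $(E,E^{-1})$ and $(E^{-1},t\mathbf M)$ are $O(T^{-\frac14})$. Similarly, using $\|\mathsf a\|_{\mathcal FL^1(\mathbb R)}^2\lesssim\|\mathsf a\|_{L^2}\|\mathsf a\|_{H^1}$ on dyadic intervals in $y$, we get
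\begin{equation}\label{Etime}
\|\Op(E(t)-E(t'))\|_{L^\infty\to L^\infty}\les K^{-\frac12}\qquad\text{for }|t-t'|\le t/K .
\end{equation}

We can now prove part (c), and we drop the normalization of $d$. Write $\cL_Fd=\cL d+G_1+G_2$ as in \eqref{acc}. Set $d_2=\int_{t_0}^tG_2$ and $d_1=d-d_2$. Then
\[
\partial_td_1=\cL d_1+G+G_1+\cL d_2,\qquad\|G_1+\cL d_2\|_Z\les K^{-\frac14}\|d\|_Y .
\]
Let $d^\sharp=\Op(E^{-1})\mathbf d_1$. Since $\partial_tE^{-1}=-E^{-1}\mathbf M$, the composition bounds give
\begin{equation}\label{sharp}
\|\partial_td^\sharp\|_Z\les\|G\|_Z+K^{-\frac14}\|d\|_Y,\qquad\|\mathbf d-\Op(E)d^\sharp\|_A\les T^{-\frac14}\|d\|_Y .
\end{equation}
With \eqref{Etime} this proves \eqref{lin2}. Put $D_0=\|d(t_0)\|_{L^\infty}+\|G\|_Z$. By \eqref{sharp}, $\|d\|_A\les D_0+K^{-\frac14}\|d\|_Y$. Finally, we return to the original equation, and apply Proposition~\ref{p:multi}(a) to $\cL_Fd$:
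\[
\|d\|_Y\les D_0+\big(D_0+K^{-\frac14}\|d\|_Y\big)^{\frac13}\|d\|_Y^{\frac23}.
\]
Since $\delta\ll\beta$, this implies \eqref{lin1}. \qed

\section{The energy estimates}\label{s:energy}

Here we prove Proposition~\ref{p:energy}. Waves of frequency above $\mu$ move very slowly, so they only feel the integral of $\fc$ along slow curves.

\medskip
{\bf A. A commuting vector field.} On positive frequencies, \eqref{para} is modeled by the differential system
\begin{equation}\label{model}
D_tw+V_xw+iq_x=0,\qquad D_tq+aw=0 .
\end{equation}
The vector field $X=a\partial_x$ satisfies $[D_t,X]=\fc X$. Hence, for solutions of \eqref{model}, the functions $z_1=X^m(aw)$ and $z_2=X^mq$ satisfy
\begin{equation}\label{zeq}
D_tz_1+ia\partial_xz_2=S_1,\qquad D_tz_2+z_1=S_2,
\end{equation}
with $S_1=([D_t,X^m]+X^m\fc)(aw)$ and $S_2=[D_t,X^m]q$. In $S_1$ and $S_2$, the coefficient of $\partial^{m-j}w$ or $\partial^{m-j}q$ is linear in $\fc,\dots,\partial^j\fc$, and polynomial in $a,\dots,\partial^ja$.

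We transfer this to \eqref{para}. Let $P_+$ be a smooth cutoff to $\xi\ge\mu$, equal to $1$ for $\xi\ge2\mu$. Set $w_j=\partial^jP_+w$ and $q_j=\partial^jP_+q$. Call an error \emph{negligible} if it is $O(T\mu^{m-\rho+3})$, in $L^2$ for the first equation and in $H^{\frac12}$ for the second. By interpolation, $\|(w,q)\|_{m-\rho}\le T\mu^{m-\rho}$. Apply $\partial^jP_+$ to \eqref{para}, for $m-\rho\le j\le m$, and use the Leibniz rule. The following terms are negligible:
\begin{itemize}
\item the contributions of $g_1$ and $g_2$;
\item the commutators with $P_+$, which involve only frequencies $O(\mu)$ of $(w,q)$;
\item the terms containing $w_i$ or $q_i$ with $i\le m-\rho+1$;
\item the errors made by replacing the remaining paraproducts by products, since $V$ and $a-1$ are bounded in $H^{3\rho}$.
\end{itemize}
Thus $w_j$ and $q_j$ solve the differentiated system \eqref{model}, up to negligible errors. We now define $z_1,z_2,S_1,S_2$ by expanding the above expressions, keeping the derivatives of order $j\ge m-\rho$, and replacing them by $w_j$ and $q_j$. Then \eqref{zeq} holds up to negligible errors, which we include in $S_1$ and $S_2$.

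\medskip
{\bf B. Local energies.} The density $e=|z_1|^2/a+\Im(\bar z_2\partial_xz_2)$ satisfies
\[
\partial_te+\partial_x\big(Ve+\Im(\bar z_2z_1)\big)=\frac{2\Re(\bar z_1S_1)-\fc|z_1|^2}a+\Im(\bar S_2\partial_xz_2+\bar z_2\partial_xS_2).
\]
Choose $\phi\approx\la x\ra^{-2}$ with spectrum in $[-1,1]$, $|\phi'|\lesssim\phi$ and $\int\phi^2=1$. For instance, convolve $\la x\ra^{-2}$ with a suitable nonnegative Schwartz function. Let $\phi_y=\phi(\cdot-y)$. Integrating the last identity against $\phi_y^2$, we get
\begin{equation}\label{flux}
\partial_t\mathcal E+\partial_y\mathcal J=\mathcal S,\qquad\mathcal E(t,y)=\int\phi_y^2\,e\,dx .
\end{equation}
The function $\phi_yq_m$ has spectrum in $[\mu-1,\infty)$, so
\[
\int\phi_y^2\,\Im(\bar q_m\partial_xq_m)\,dx=\|\Lambda(\phi_yq_m)\|_{L^2}^2\ge(\mu-1)\|\phi_yq_m\|_{L^2}^2 .
\]
For $j\ge1$, the pair $(w_{m-j},q_{m-j})$ is obtained from $(w_m,q_m)$ by convolution with a kernel whose $L^1(\la x\ra^2dx)$ norm is $O(\mu^{-j})$. The coefficients in $z_1-w_m$ and $z_2-q_m$ are $O(\e_1)$ in $W^{1,\infty}$. Therefore
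\begin{equation}\label{pos}
\mathcal E=(1+O(\e_1))\big(\|\phi_yw_m\|_{L^2}^2+\|\Lambda(\phi_yq_m)\|_{L^2}^2\big),\qquad|\mathcal J|\lesssim\lambda^{-\frac12}\mathcal E .
\end{equation}
Since $(w,q)$ is real, integration in $y$ gives
\begin{equation}\label{equiv}
\|(w,q)\|_m^2=(2+O(\e_1))\int\mathcal E\,dy+O(T^2\mu^{2m-2\rho}).
\end{equation}

The terms with $S_2$ contribute $2\Im\int\overline{\phi_yS_2}\,\partial_x(\phi_yz_2)\,dx$ to $\mathcal S$. Hence
\[
|\mathcal S|\lesssim\mathcal E^{\frac12}\big(\|\phi_yS_1\|_{L^2}+\|\phi_yS_2\|_{H^{1/2}}+\|\phi_y\fc z_1\|_{L^2}\big).
\]
Let $\mathcal Q=\la x\ra^{-2}*\sum_{i\le\rho+2}|\partial^i\fc|$. It controls $\fc$ in $W^{\rho+1,\infty}$ on unit intervals, and it satisfies $\la x\ra^{-2}*\mathcal Q\lesssim\mathcal Q$ and $\|\mathcal Q\|_{*,J}\lesssim\e_1$. Apart from the negligible errors, a unit partition of unity bounds the last bracket by $\la y\ra^{-2}*(\mathcal Q\mathcal E^{\frac12})$. With $\mathbf E=\sup_J\int\mathcal E\,dy$, we arrive at
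\begin{equation}\label{source}
\|\mathcal S\|_{L^1(J\times\mathbb R)}\lesssim\iint\mathcal Q\mathcal E\,dydt+T^2\mu^{m-\rho+3}\mathbf E^{\frac12}.
\end{equation}

\medskip
{\bf C. The ghost weight.} Define
\[
\Gamma(t,y)=\sup\Big\{\int_{t_1}^t\mathcal Q(t',x(t'))\,dt':\ |x'|\le\lambda^{-\frac13},\ x(t)=y\Big\}.
\]
This is a Lipschitz function with $0\le\Gamma\lesssim\e_1$. Extending curves by straight segments shows that $\Gamma_t-\lambda^{-\frac13}|\Gamma_y|\ge\mathcal Q$ almost everywhere. By \eqref{flux} and \eqref{pos},
\[
\iint\mathcal Q\mathcal E\le\iint\Gamma_t\mathcal E+\Gamma_y\mathcal J=\int\Gamma\mathcal E\,dy\Big|_{t=t_2}-\iint\Gamma\mathcal S\lesssim\e_1\big(\mathbf E+\|\mathcal S\|_{L^1}\big).
\]
Together with \eqref{source}, this gives $\|\mathcal S\|_{L^1}\lesssim\e_1\mathbf E+\e_1^{-1}T^4\mu^{2m-2\rho+6}$. Finally, $\mathbf E\le\int\mathcal E(t_1)\,dy+\|\mathcal S\|_{L^1}$. As $\rho\gg\delta^{-1}$, the proposition follows from \eqref{equiv}. \qed

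\section{The asymptotic profile, and random data}\label{s:end}

\subsection{Proof of Theorem~\ref{t:global}(b)}
In each block after the first, $Fe^{-ib|F|^2\log t}$ does not depend on $t$. The function $b$ is bounded, so the map $z\mapsto ze^{-ib|z|^2\log t}$ has Lipschitz constant $O(\log T)$ in the unit disk. By \eqref{finish}, the function $fe^{-ib|f|^2\log t}$ therefore varies by $\les T^{-\gamma}$ in each block. Hence it converges uniformly to a limit $f_\infty=O(\e)$, and
\[
f=f_\infty e^{ib|f_\infty|^2\log t}+O_{L^\infty}(t^{-\gamma/2}).
\]
Set $\Psi=f_\infty/W$, so that $b|f_\infty|^2=b_0\xi^4|\Psi|^2$. Since $\la\xi\ra^{k-1}W^{-1}\in L^2$, we obtain the asymptotic formula for $v$. It carries over to $u$ because $\|\cB(u)\|_{H^{k-3}}\lesssim t^{-\gamma/2}$, by \eqref{L5} and \eqref{finish}. \qed

\subsection{Proof of Corollary~\ref{c:random}}
We may take $s$ to be an integer and $\theta<1$. In case (a) we set $\theta=0$. Let $u_j=\chi(\cdot-j)u_0$, and let $\mathbf u=\sum g_ju_j$ be the randomized data. For $2\le p<\infty$ and $l\le s$, the Hausdorff--Young inequality gives $\|\xi^l\hat u_j\|_{W^{\theta,p}}\lesssim\la j\ra^\theta\|u_j\|_{H^s}$, where $W^{\theta,p}$ is the Bessel potential space. By the inequalities of Khintchine and Minkowski, for $q\ge p$,
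\[
\Big(\mathbb E\,\|\xi^l\hat{\mathbf u}\|_{W^{\theta,p}}^q\Big)^{\frac1q}\lesssim\sqrt q\,\Big(\sum_j\la j\ra^{2\theta}\|u_j\|_{H^s}^2\Big)^{\frac12}\lesssim\sqrt q\,\e .
\]
Take $q=c/\e$ with $c$ small. By Chebyshev's inequality, all these norms are at most a small multiple of $\e^{\frac12}$, outside a set of probability $e^{-c/\e}$. For (a) we apply Theorem~\ref{t:ag}, with $\e^{\frac12}$ and $2N$ in place of $\e$ and $N$. For (b) we take $p>2/\theta$, so that $W^{\theta,p}\subset C^{\theta/2}$, and apply Theorem~\ref{t:global}. \qed

\end{document}
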